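\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Diam}{\mathrm{Diam}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Cusp}{\mathrm{Cusp}}
\newcommand{\Crossing}{\mathrm{cr}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Hyperbolic volume and diameter of boundary slope set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diameter of the boundary slope set of a hyperbolic knot is bounded from below in terms of hyperbolic geometry, provided that the meridian is not a boundary slope. This gives finiteness theorems for knots of bounded diameter. The bounds come from a maximum principle for the volume of representations.
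\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a knot in a closed orientable $3$-manifold $N$. Suppose that $K$ is \textit{hyperbolic}, so that $N\setminus K$ has a complete hyperbolic metric of finite volume. The geometric complexity of $K$ is measured by the volume $\Vol(K)$ of this metric and by the volume $\Cusp(K)$ of the maximal cusp. If $N$ is itself hyperbolic, there is also the length $\ell(K)$ of the closed geodesic of $N$ homotopic to $K$, taken to be $0$ if $K$ is null-homotopic.

We compare these with a topological complexity. A \textit{boundary slope} of $K$ is the slope of the boundary curves of an orientable, incompressible and boundary-incompressible surface in the exterior $E$ of $K$. A hyperbolic knot has finitely many boundary slopes \cite{H}, and at least two \cite{CS84,CCGLS}. A choice of longitude turns the non-meridional slopes into rational numbers. The \textit{diameter} $\Diam(K)$ is the largest difference of two non-meridional boundary slopes. It does not depend on the longitude.

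We prove that geometric complexity forces the boundary slopes apart.

\begin{theorem}[Main Theorem]\label{Thm:Main}
Let $K\subset N$ be a hyperbolic knot whose meridian is not a boundary slope.
\begin{enumerate}
\item If $N=S^3$, then
\[
\Diam(K)\ \ge\ \frac{1}{82}\,\frac{\Cusp(K)^{4/3}}{\Vol(K)^{1/3}}.
\]
\item If $N$ is hyperbolic, then
\[
\Diam(K)\ \ge\ \frac{\pi}{4}\,\frac{\ell(K)^2}{\Vol(K)}.
\]
\end{enumerate}
\end{theorem}

Ichihara and Mizushima \cite{IM1} compared the diameter with the crossing number $\Crossing(K)$. They proved $\Diam(K)\le 2\,\Crossing(K)$ for Montesinos knots and suggested that this holds for all knots in $S^3$. That turned out to be false: the ratio of diameter to crossing number is unbounded \cite{IMNS}. There remains the opposite question, whether a complicated knot must have a large diameter. Lower bounds linear in $\Crossing(K)$ are known for alternating knots and for Montesinos knots \cite{IM1,IM2}, where the surfaces can be written down. For general knots, the known bound is the theorem of Culler and Shalen \cite{CS99} that $\Diam(K)\ge2$ for a non-trivial knot in $S^3$ whose meridian is not a boundary slope. The case of equality is studied in \cite{D}, cables are treated in \cite{KS}, and a version involving the Culler--Shalen norm is given in \cite{IMS}.

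Theorem \ref{Thm:Main} has the same hypothesis on the meridian as \cite{CS99}. To our knowledge it gives the first lower bounds which grow with the geometry and require no special diagram. In the following two settings it shows that a bound on the diameter leaves only finitely many knots.

\begin{corollary}\label{Cor:Bridge}
For every $b\ge2$ and $\varepsilon>0$ there is a constant $c>0$ with the following property. Let $K\subset S^3$ be a hyperbolic knot of bridge number at most $b$, whose complement has no closed geodesic shorter than $\varepsilon$ and whose meridian is not a boundary slope. Then
\[
\Diam(K)\ \ge\ c\,\Vol(K).
\]
Only finitely many such knots have diameter below a given bound.
\end{corollary}

\begin{corollary}\label{Cor:Geodesic}
For every closed orientable hyperbolic $3$-manifold $N$ there is a constant $c>0$ such that
\[
\Diam(K)\ \ge\ c\,\ell(K)^{1/5}
\]
for every simple closed geodesic $K\subset N$ whose meridian is not a boundary slope. Only finitely many such geodesics have diameter below a given bound.
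\end{corollary}

The method also gives a quantitative form of the existence of two boundary slopes, with no hypothesis on a meridian.

\begin{theorem}\label{Thm:Angle}
There is a universal constant $c>0$ such that every orientable one-cusped hyperbolic $3$-manifold of finite volume $V$ has two boundary slopes which meet at an angle of at least $c\,V^{-1/3}$ on the cusp torus.
\end{theorem}

The constant $1/82$ is not optimized, and (1) improves on the bound $2$ only when the cusp is large. The order of growth in (1) is attained, however. The two-bridge knot with Conway notation $(2,2,\ldots,2)$ of length $2n$ satisfies the hypothesis and has diameter $8n$ \cite{HT,MMR}, while its volume and cusp volume are both comparable to $n$ \cite{LP}. We expect that the inequality of Corollary \ref{Cor:Bridge} holds with a constant independent of $b$ and $\varepsilon$, but we do not prove this.

The proof rests on two known properties of a curve of $\SL$-representations \cite{CCGLS}: its ends determine boundary slopes, and it carries a bounded volume function. Guilloux and March\'e \cite{GM} showed that a non-constant volume function has local extrema only where the peripheral eigenvalues have modulus one. Our new tool is a maximum principle for a combination of the volume and two translation lengths. It bounds the peripheral holonomy along the whole curve in terms of the boundary slopes and $\Vol(K)$ alone (Proposition \ref{Prop:Lengths}). Section 2 states the results that we quote. Section 3 proves the main theorem, and Section 4 proves the other three statements.

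\section{Preliminary}

Throughout, $K$ is a hyperbolic knot with exterior $E$, meridian $\mu$ and longitude $\lambda$, and $V=\Vol(K)$. The class $s\mu+\lambda\in H_1(\partial E;\R)$ has slope $s$. The intersection number of two classes is written $\xi\cdot\eta$.

\subsection{Curves of representations}

\subsubsection{Length functions}

We call a representation $\rho\colon\pi_1E\to\SL$ \textit{movable} if it lies on an irreducible algebraic curve in $\mathrm{Hom}(\pi_1E,\SL)$ along which the trace of some element of $\pi_1\partial E$ is not constant. Any two points of an irreducible variety lie on an irreducible curve. Hence $\rho$ is movable as soon as some peripheral trace is non-constant on an irreducible component containing $\rho$. This happens, for example, if $\rho$ is a limit of representations whose characters on $\pi_1\partial E$ differ from that of $\rho$.

Fix such a curve, and let $m$ and $l$ be the eigenvalues of the images of $\mu$ and $\lambda$ on a common eigenvector. After normalizing the curve and passing to a branched double cover if necessary, $m$ and $l$ become meromorphic functions on a compact connected Riemann surface. They are not both constant. We call their zeros and poles \textit{punctures}, and denote the complement of the punctures by $Z$. Thus $Z$ is connected and non-compact, and each representation on the curve is represented by a point of $Z$.

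For $\xi=\alpha\mu+\beta\lambda\in H_1(\partial E;\R)$, put
\[
x_\xi=2\alpha\log|m|+2\beta\log|l|.
\]
This is a harmonic function on $Z$. If $\xi$ is integral, then $|x_\xi|$ is the translation length of its image in $\mathbb{H}^3$. A product $x_\xi x_\eta$ depends only on the representation, and not on the eigenvector.

\subsubsection{Boundary slopes}

The punctures are related to surfaces by Culler--Shalen theory.

\begin{theorem}[\cite{CS83,CCGLS}]\label{Thm:Detect}
For each puncture there is a non-zero class $\xi$, representing a boundary slope, such that $x_\xi$ is bounded near the puncture.
\end{theorem}

\subsubsection{Volume}

Every representation $\rho$ has a volume $\vol(\rho)$, and $|\vol(\rho)|\le V$ \cite{D,F}. Its variation is given by Hodgson's formula. We write $*$ for the Hodge star on $Z$, so that $*d\log|f|=d\arg f$ for a holomorphic function $f$.

\begin{theorem}[\cite{Ho,CCGLS,D,F}]\label{Thm:Volume}
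There is a smooth function $w\colon Z\to[-V,V]$ which equals $\vol(\rho)$ at each point that represents a representation $\rho$ and has $(m,l)\neq(\pm1,\pm1)$. For any real classes with $|\xi\cdot\eta|=1$,
\[
2\,dw=\pm\,(x_\eta\,{*dx_\xi}-x_\xi\,{*dx_\eta}).
\]
\end{theorem}

The formula is usually stated for $(\xi,\eta)=(\mu,\lambda)$, and the general case follows by bilinearity. The function $\vol(\rho)$ gives $w$ off a finite subset of $Z$, over which $w$ extends because the right side is a smooth closed form. Normalizations vary in the literature. Ours is the geometric one, which agrees with the Schl\"afli formula \eqref{Eq:Schlafli} below.

\subsection{Hyperbolic structures}

\subsubsection{Cusps}\label{Sub:Cusps}

On the boundary of the maximal cusp, every essential closed curve has length at least $1$. For a knot in $S^3$, the meridian has length at most $6$ by \cite{A,L}.

\subsubsection{Cone-manifolds}\label{Sub:Cone}

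Let $K\subset S^3$. By the orbifold theorem \cite{BP}, the $4$-fold cyclic branched cover of $K$ is hyperbolic, with the covering group acting by isometries. The quotient is a hyperbolic cone-manifold $C_{\pi/2}$ with cone angle $\pi/2$ along $K$. By Kojima's theorem \cite{K}, it belongs to a family of hyperbolic cone-manifolds $C_\theta$, $0<\theta\le\pi/2$, with cone angle $\theta$, which converges to the complete structure as $\theta\to0$. If $\ell_\theta$ is the length of the singular locus, then
\begin{equation}\label{Eq:Schlafli}
\frac{d}{d\theta}\Vol(C_\theta)=-\frac{\ell_\theta}{2},
\qquad \lim_{\theta\to0}\Vol(C_\theta)=V .
\end{equation}

\subsubsection{Dehn surgery space}

Scale the cusp torus to have area $1$. This makes $H_1(\partial E;\R)$ a Euclidean plane. A hyperbolic structure with a singularity of Dehn surgery type has a complex length homomorphism $\mathcal{L}\colon H_1(\partial E;\R)\to\mathbb{C}$, with $\mathrm{Re}\,\mathcal{L}(\xi)=x_\xi$. Its \textit{visual area} is $|\mathrm{Im}(\overline{\mathcal{L}(\mu)}\mathcal{L}(\lambda))|$.

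\begin{theorem}[Theorems 1.2, 5.12 and Corollary 5.13 of \cite{HK}]\label{Thm:HK}
There is a universal constant $c_0>0$ with the following property. For each $\zeta\in H_1(\partial E;\R)$ of length $8$, the complete structure can be deformed through structures with $\mathcal{L}(\zeta)=it$, $0<t\le2\pi$. At $t=2\pi$ the volume lies between $V-0.198$ and $V$, and the visual area is at least $c_0$.
\end{theorem}

These structures and the $C_\theta$ are joined to the complete structure by paths along which the peripheral holonomy is nowhere locally constant. So their holonomy representations lift to $\SL$ and are movable. For each of them, $|\vol(\rho)|$ is the volume of the structure.

\subsubsection{Scalar curvature}

We need the following consequence of Perelman's work.

\begin{theorem}[see \cite{AST}]\label{Thm:Perelman}
On a closed hyperbolic $3$-manifold, a smooth metric of scalar curvature at least $-6$ has volume at least the hyperbolic volume.
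\end{theorem}

\section{Proof of the main theorem}

We first prove the maximum principle, which is a statement about harmonic functions. We apply it to a curve of representations, and then evaluate the result at the holonomy of a hyperbolic structure.

\subsection{Translation lengths and volume}

The idea of the next lemma is that $(p,2w)$ is a harmonic map to the half-plane $\{(p,W):p>0\}$ with the brachistochrone metric $(dp^2+dW^2)/p$. The geodesics of this metric are cycloids, and the image has to stay under the cycloid arch joining $(0,-2V)$ to $(0,2V)$. The proof checks this directly.

\begin{lemma}\label{Lem:Max}
Let $Z$ be a connected non-compact Riemann surface. Let $X$ and $Y$ be real harmonic functions on $Z$, and put $p=XY$. Let $w\colon Z\to[-V,V]$ be a smooth function with
\[
2\,dw=\pm\,(Y\,{*dX}-X\,{*dY}).
\]
Assume that $\{p\ge t\}$ is compact for every $t>0$. Then, everywhere on $Z$,
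\begin{equation}\label{Eq:Key}
p\le\frac{4V}{\pi}
\qquad\text{and}\qquad
p^3\le\frac{36}{\pi}\,V\,(V-|w|)^2 .
\end{equation}
\end{lemma}

\begin{proof}
It is enough to work on the open set $\{p>0\}$. Put $W=2w$. In a conformal coordinate we have $\nabla W=\pm J(Y\nabla X-X\nabla Y)$, where $J$ is the rotation by a right angle. Hence $|\nabla p|^2-|\nabla W|^2=4p\,\nabla X\cdot\nabla Y$, while $\Delta p=2\,\nabla X\cdot\nabla Y$. Moreover, the field $p^{-1}\nabla W=\pm J\nabla\log(X/Y)$ has zero divergence. Therefore
\begin{equation}\label{Eq:Harmonic}
2p\,\Delta p=|\nabla p|^2-|\nabla W|^2,
\qquad
p\,\Delta W=\nabla p\cdot\nabla W .
\end{equation}

The function $(\phi+\sin\phi\cos\phi)/\cos^2\phi$ maps $(-\pi/2,\pi/2)$ onto $\R$ and has positive derivative. So there are unique smooth functions $h>0$ and $\phi\in(-\pi/2,\pi/2)$ on $\{p>0\}$ such that
\[
p=h\cos^2\phi,\qquad W=h\,(\phi+\sin\phi\cos\phi).
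\]
Writing $s=\sin\phi$ and $c=\cos\phi$, we have
\begin{equation}\label{Eq:Gradients}
\nabla p=c^2\,\nabla h-2hsc\,\nabla\phi,
\qquad
\nabla W=(\phi+sc)\,\nabla h+2hc^2\,\nabla\phi ,
\end{equation}
and so
\begin{equation}\label{Eq:Gradh}
(1+\phi\tan\phi)\,\nabla h=\nabla p+\tan\phi\,\nabla W .
\end{equation}
Let $\equiv$ denote equality up to a term $\mathbf{b}\cdot\nabla h$, where $\mathbf{b}$ is a smooth vector field. Substituting \eqref{Eq:Gradients} in \eqref{Eq:Harmonic} gives
\[
\Delta p\equiv2h(s^2-c^2)\,|\nabla\phi|^2,
\qquad
\Delta W\equiv-4hsc\,|\nabla\phi|^2 .
\]
Now take the divergence of \eqref{Eq:Gradh}:
\begin{align*}
(1+\phi\tan\phi)\,\Delta h
&\equiv\Delta p+\tan\phi\,\Delta W+c^{-2}\,\nabla\phi\cdot\nabla W\\
&\equiv2h\,(s^2-c^2-2s^2+1)\,|\nabla\phi|^2=0 .
\end{align*}
Since $1+\phi\tan\phi\ge1$, the function $h$ locally solves an equation $\Delta h+\mathbf{b}\cdot\nabla h=0$. It therefore obeys Hopf's strong maximum principle.

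We claim that $h\le4V/\pi$. Suppose that $h$ takes a value $h_1>4V/\pi$. On the set $\{h\ge h_1\}$ we have $|\phi+sc|\le2V/h_1<\pi/2$. So $\phi$ stays away from $\pm\pi/2$ on this set, and $p$ has a positive lower bound there. By the assumption on $p$, the set is compact. Thus $h$ attains its maximum. The set where it does so is compact, and it is open by the strong maximum principle. This is impossible, since $Z$ is connected and non-compact. The claim follows.

As $p\le h$, we get the first inequality of \eqref{Eq:Key}. For the second, note that $|w|=h\int_0^{|\phi|}\cos^2t\,dt$ and $V\ge\pi h/4=h\int_0^{\pi/2}\cos^2t\,dt$. Hence
\[
V-|w|\ \ge\ h\int_{|\phi|}^{\pi/2}\cos^2t\,\sin t\,dt
=\frac{hc^3}{3}=\frac{p^{3/2}}{3\sqrt h}.
\]
Squaring and using $h\le4V/\pi$ completes the proof.
\end{proof}

The boundary slopes supply the compactness assumption.

\begin{proposition}\label{Prop:Lengths}
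Let $\xi,\eta\in H_1(\partial E;\R)$ satisfy $|\xi\cdot\eta|=1$. Assume that each boundary slope is represented by a combination of $\xi$ and $\eta$ with non-negative coefficients. Then, for every movable representation $\rho$, the number $p=x_\xi(\rho)\,x_\eta(\rho)$ satisfies
\[
p\le\frac{4V}{\pi}
\qquad\text{and}\qquad
p^3\le\frac{36}{\pi}\,V\,\bigl(V-|\vol(\rho)|\bigr)^2 .
\]
\end{proposition}

\begin{proof}
We may assume $p>0$, so that $(m,l)\ne(\pm1,\pm1)$ at $\rho$. Take the surface $Z$ of a curve through $\rho$, and put $X=x_\xi$ and $Y=x_\eta$. By Theorem \ref{Thm:Volume} and Lemma \ref{Lem:Max}, it suffices to prove that $\limsup XY\le0$ at each puncture.

In a coordinate $z$ centered at a puncture,
\[
X=\alpha\log|z|+X_1(z),\qquad Y=\beta\log|z|+Y_1(z),
\]
where $X_1$ and $Y_1$ are harmonic near $0$ and $(\alpha,\beta)\ne(0,0)$. By Theorem \ref{Thm:Detect}, some non-trivial combination of $\alpha$ and $\beta$ with non-negative coefficients vanishes. Thus $\alpha\beta\le0$. If $\alpha\beta<0$, then $XY\to-\infty$.

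Otherwise we may assume $\alpha=0$ and $\beta\ne0$. The integral of $Y\,{*dX}-X\,{*dY}$ over the circle $|z|=r$ tends to $-2\pi\beta X_1(0)$ as $r\to0$. This form is exact by Theorem \ref{Thm:Volume}, so $X_1(0)=0$. Then $X=O(|z|)$ and $XY\to0$.
\end{proof}

\subsection{Volume and diameter}

Assume now that the meridian is not a boundary slope. Let $s_-<s_+$ be the least and greatest boundary slopes, and put $D=s_+-s_-=\Diam(K)$. The classes
\[
\xi=(s_-\mu+\lambda)/\sqrt D,\qquad \eta=(s_+\mu+\lambda)/\sqrt D
\]
satisfy the assumptions of Proposition \ref{Prop:Lengths}. Let $\rho$ be movable, with $\rho(\mu)$ elliptic or trivial, and let $\ell$ be the translation length of $\rho(\lambda)$. Then $x_\mu=0$ and $p=\ell^2/D$. We obtain
\begin{equation}\label{Eq:Elliptic}
\ell^2\le\frac{4}{\pi}\,VD
\qquad\text{and}\qquad
\ell^6\le\frac{36}{\pi}\,VD^3\,\bigl(V-|\vol(\rho)|\bigr)^2 .
\end{equation}
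The two parts of the main theorem use one of these inequalities each.

\subsubsection{Case of the $3$-sphere}

Let $K\subset S^3$, and put $\delta(\theta)=V-\Vol(C_\theta)$ for the cone-manifolds of \S\ref{Sub:Cone}. We estimate $\delta(\pi/2)$ from both sides.

\begin{lemma}\label{Lem:Upper}
If the meridian is not a boundary slope, then
\[
\delta(\pi/2)^4\le\frac{\pi^5}{1296}\,VD^3 .
\]
\end{lemma}

\begin{proof}
By \eqref{Eq:Schlafli}, $\delta$ is positive and $\delta'=\ell_\theta/2$. Apply \eqref{Eq:Elliptic} to the holonomy of $C_\theta$. It gives
\[
\frac{d}{d\theta}\,\delta^{2/3}=\frac{\ell_\theta}{3\,\delta^{1/3}}
\le\frac13\Bigl(\frac{36}{\pi}\,VD^3\Bigr)^{1/6}.
\]
Integrate from $0$ to $\pi/2$ and take the sixth power.
\end{proof}

For the lower estimate we close up the cusp with a metric of scalar curvature at least $-6$. This use of Theorem \ref{Thm:Perelman} follows \cite{AST}, and the metric is a variant of the toral black hole metric used in \cite{An}.

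\begin{lemma}\label{Lem:Lower}
For every hyperbolic knot $K\subset S^3$, we have $\delta(\pi/2)\ge(0.16)^2\,\Cusp(K)$.
\end{lemma}

\begin{proof}
The interior of the maximal cusp is $(0,1)\times T$ with the metric $r^{-2}dr^2+r^2(du^2+dv^2)$. Here $T$ is a flat torus of area $2\,\Cusp(K)$, and we choose the coordinates so that the meridian is the translation by $(a,0)$, with $0<a\le6$.

Put $r_0=0.16$. Then
\[
3r_0+\frac{r_0^2}{1-r_0}<0.52<\frac{\pi}{6}\le\frac{\pi}{a}.
\]
So the affine function with value $r_0^3$ and derivative $3r_0^2-\pi r_0/a$ at $r_0$ is negative at $r=1$. Smoothing its positive part, we get a smooth, convex, non-increasing function $\kappa$ on $[r_0,1]$ which agrees with it near $r_0$ and vanishes near $1$. Put $F(r)=r^2-\kappa(r)/r$. Then $F(r_0)=0$ and $F'(r_0)=\pi/a$. Also $F>0$ on $(r_0,1]$, because $rF$ is increasing.

Replace the cusp by $(r_0,1)\times T$ with the metric
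\[
F^{-1}dr^2+F\,du^2+r^2dv^2 .
\]
This agrees with the hyperbolic metric near $r=1$. Its scalar curvature is
\[
-F''-\frac{2F'}{r}=-\frac{(rF)''}{r}=-6+\frac{\kappa''}{r}\ge-6 .
\]
Its volume form is $r\,dr\,du\,dv$, as before, so the total volume is now $V-r_0^2\,\Cusp(K)$.

At $r=r_0$ the meridians collapse. The completion is $S^3$, with cone angle $aF'(r_0)/2=\pi/2$ along $K$. Since $r_0$ is a simple zero of $F$, the functions $r$ and $\sqrt F$ extend smoothly as an even and an odd function of the distance from $K$. Hence the metric lifts to a smooth metric on the $4$-fold cyclic branched cover. Theorem \ref{Thm:Perelman} gives $4\,\Vol(C_{\pi/2})\le4\,(V-r_0^2\,\Cusp(K))$.
\end{proof}

Since $1296\,(0.16)^8/\pi^5>1.818\times10^{-6}>82^{-3}$, Lemmas \ref{Lem:Upper} and \ref{Lem:Lower} give part (1) of Theorem \ref{Thm:Main}.

\subsubsection{Case of a hyperbolic manifold}

Let $N$ be hyperbolic. Lift its holonomy to $\SL$, and let $\rho_0$ be the composition with the surjection $\pi_1E\to\pi_1N$. Then $\rho_0(\mu)=I$, and $\rho_0(\lambda)$ has translation length $\ell(K)$.

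\begin{lemma}\label{Lem:Movable}
If $\ell(K)>0$, then $\rho_0$ is movable.
\end{lemma}

\begin{proof}
The representation $\rho_0$ is irreducible, and its peripheral image is not central. Let $R$ be an irreducible component of $\mathrm{Hom}(\pi_1E,\SL)$ containing it. By Thurston's dimension bound \cite[Proposition 3.2.1]{CS83}, the character is not constant on $R$.

Suppose that the trace of $\mu$ is constant on $R$, and hence equal to $2$. For $\rho\in R$ near $\rho_0$, the matrix $\rho(\mu)$ commutes with the loxodromic matrix $\rho(\lambda)$. So it is diagonalizable, and equals $I$. Thus $\rho$ factors through $\pi_1N$, and it is conjugate to $\rho_0$ by Weil's local rigidity theorem. Then the character is constant on a non-empty open subset of $R$, and therefore on $R$. This is a contradiction.
\end{proof}

Part (2) is trivial if $\ell(K)=0$. Otherwise it is the first inequality of \eqref{Eq:Elliptic} for $\rho_0$. This completes the proof of Theorem \ref{Thm:Main}.

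\section{Proof of the consequences}

\subsection{Knots of bounded bridge number}

The next lemma uses a sweepout by surfaces of bounded area, in the spirit of \cite{BCW}. It depends on the planarity of bridge spheres.

\begin{lemma}\label{Lem:Bridge}
For every $b\ge2$ and $\varepsilon>0$ there is a constant $C$ such that $\Vol(K)\le C\,\Cusp(K)$ for each hyperbolic knot $K\subset S^3$ of bridge number at most $b$ whose complement has no closed geodesic shorter than $\varepsilon$.
\end{lemma}

\begin{proof}
Let $M=S^3\setminus K$, let $U$ be the open maximal cusp, and let $f$ be the distance from $U$. The set $\{f\le r\}$ has volume at most $e^{2r}\Cusp(K)$. So it suffices to bound $f$ in terms of $b$ and $\varepsilon$.

We may assume $\varepsilon<0.9$. By \S\ref{Sub:Cusps}, a parabolic element moves each point outside its horoball by at least $2\sinh^{-1}(1/2)>0.9$. Hence a loop shorter than $\varepsilon$ which meets $M\setminus U$ is null-homotopic.

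Write $K$ as a plat on $2b$ strings, and cut $E$ along level spheres into blocks $B_1,\ldots,B_n$. The first and last blocks are exteriors of trivial tangles, and each of the others contains one crossing. Each $S_j=B_j\cap B_{j+1}$ is a sphere with $2b$ holes. Fix a triangulation of this surface and extend it over each of the finitely many kinds of block. We get a number $k$, depending only on $b$, such that each $B_j$ has at most $k$ tetrahedra and each $S_j$ has at most $k$ triangles.

Embed $E$ in $M$ with $M\setminus\mathrm{int}\,E\subset U$, and straighten the simplices. Since horoballs are convex, this gives a map $g\colon(E,\partial E)\to(M,U)$, homotopic to the inclusion as a map of pairs. Each tetrahedron now has volume less than $2$, and each $g|S_j$ has area at most $A=\pi k$.

Put $R=2+2A/\varepsilon$, and let $\Omega$ be a connected open subset of $\{f>R+1\}$. We claim that
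\begin{equation}\label{Eq:Omega}
\Vol(\Omega)\le2k+A+1 .
\end{equation}
Let $G_j$ be the $3$-chain $g(B_1\cup\dots\cup B_j)$, and let $\nu_j$ be the integral over $\Omega$ of its local degree. Then $\nu_0=0$, $\nu_n=\Vol(\Omega)$ and $|\nu_j-\nu_{j-1}|\le2k$. We shall find integers $d_j$, with $d_0=0$ and $d_n=1$, such that
\begin{equation}\label{Eq:Degree}
|\nu_j-d_j\Vol(\Omega)|\le(A+1)/2 .
\end{equation}
Two consecutive $d_j$ must differ, so \eqref{Eq:Omega} will follow.

Let $0<j<n$. Choose a smooth function $f_1$ with $|f_1-f|<1/2$ and $|\nabla f_1|\le2$. By the coarea formula and Sard's theorem, there is $t\in(1,R)$, regular for $f_1\circ g$ on every simplex of $S_j$, such that the level curves at height $t$ have images of total length less than $\varepsilon$. These curves bound the subsurface $P=\{f_1\circ g\ge t\}$ of $S_j$. Their images are null-homotopic. Cap each one by the geodesic cone from one of its points. The caps have total area less than $1$, and they miss $\Omega$.

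Because $P$ is planar, $g|P$ and the caps form a union of singular spheres, of total area at most $A+1$. These lift to $\mathbb{H}^3$, where the geodesic cone on a surface has volume at most half its area. So the spheres bound an integral $3$-chain $Q$ of mass at most $(A+1)/2$. The boundary of $G_j-Q$ is supported in $g(S_j\setminus\mathrm{int}\,P)$, the caps and $g(\partial E)$, and so it misses $\Omega$. Therefore $G_j-Q$ has a constant integer degree $d_j$ over $\Omega$. This proves \eqref{Eq:Degree} and \eqref{Eq:Omega}.

Finally, suppose that $f(y)=R+1+r$ with $r>0$, and take for $\Omega$ the open ball of radius $r$ about $y$. It contains $\lfloor r/\varepsilon\rfloor$ disjoint embedded balls of radius $\varepsilon/2$, centered on a shortest path from $y$ to the cusp. By \eqref{Eq:Omega}, $r$ is bounded in terms of $b$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Bridge}]
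Theorem \ref{Thm:Main}(1) and Lemma \ref{Lem:Bridge} give the inequality with $c=C^{-4/3}/82$. By the J{\o}rgensen--Thurston theorem \cite{T}, only finitely many hyperbolic $3$-manifolds have volume below a given bound and no closed geodesic shorter than $\varepsilon$. A knot is determined up to mirror image by its complement \cite{GL}.
\end{proof}

\subsection{Closed geodesics}

The complement of a simple closed geodesic is hyperbolic \cite{K}. Counting crossings would give $\Vol(K)=O(\ell(K)^2)$, which is just too weak for Theorem \ref{Thm:Main}(2). We improve it by using two results of combinatorial geometry. Here $\tilde O$ hides a fixed power of the logarithm.
\begin{itemize}
\item[(a)] Any $n$ lines in general position in $\R^3$ can be cut at $\tilde O(n^{3/2})$ points so that the relation ``passes over'' among the pieces has no cycle \cite{AS}.
\item[(b)] Given $n$ lines in the plane and $1\le r\le n$, the plane can be divided into $O(r^2)$ possibly unbounded triangles, the interior of each meeting at most $n/r$ of the lines \cite{CF}.
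\end{itemize}
The \textit{length} of a presentation is the sum of the lengths of its relators.

\begin{lemma}\label{Lem:Tangle}
Let $\sigma\subset\R^3$ be a tetrahedron, and let $T\subset\sigma$ be a union of disjoint properly embedded polygonal arcs. Let some based polygonal loops in $\sigma\setminus T$ be given. If the arcs and loops have $n$ segments in all, then $\pi_1(\sigma\setminus T)$ has a presentation of length $\tilde O(n^{7/4})$ in which each given loop is a generator.
\end{lemma}

\begin{proof}
Enclose $\sigma$ in a vertical prism over a square, for a generic vertical direction. Extend the arcs to the wall of the prism along rays from a generic interior point of $\sigma$. This does not change the group. Move the base point high above the arcs, so that each loop becomes a polygonal path whose ends are joined to the base point from above. After a perturbation, the arcs and paths project to a generic diagram with $O(n)$ segments.

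Apply (a) to a slight perturbation of the lines containing the segments. We obtain $\tilde O(n^{3/2})$ marked points on the diagram, among which we include all vertices, such that ``passes over'' is acyclic on the pieces between them. Apply (b) with $r=n^{3/4}$ to the projected lines, and translate the triangles slightly into general position. Then, for one marked point after another, divide the cell containing it by a generic chord through it which separates the incident pieces. The square is now divided into $\tilde O(n^{3/2})$ convex cells. In each cell the diagram consists of $k=O(n^{1/4})$ chords. By acyclicity, we may picture these chords as horizontal, at distinct heights.

Take a Wirtinger generator $y_z$ for each point $z$ where the diagram of $T$ meets the boundary of a cell. For a chord $\gamma$, let $\omega_\gamma$ be the loop which descends from the base point, runs just above $\gamma$, and returns. Slide this loop horizontally to the wall of the cell. We see that $\omega_\gamma$ is the ordered product of those $y_z^{\pm1}$, along a boundary arc joining the ends of $\gamma$, for which $z$ is an end of a chord of $T$ higher than $\gamma$.

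Each chord $\gamma$ of $T$ gives a relation: $\omega_\gamma$ conjugates the generator at its start to the generator at its end. These relations present the group. Indeed, within one cell, both these relations and the Wirtinger relations just express all the other generators, from the top chord downward, in terms of the generators at the starts of the chords.

It remains to write the words $\omega_\gamma$ economically. In a cell, arrange the boundary points in order as the leaves of a balanced binary tree. Go through the chords from top to bottom. At each stage, label each node by the ordered product of those $y_z^{\pm1}$ below it which belong to chords already passed. Passing a chord changes $O(\log(2k))$ labels. Make each new label a generator, defined by a relator of length at most $3$. When $\gamma$ is reached, $\omega_\gamma^{\pm1}$ is a product of $O(\log(2k))$ current labels, and we make it a generator too.

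Thus a cell contributes length $O(k\log(2k))$, and the total is $\tilde O(n^{7/4})$. Each given loop is the product of the $\omega_\gamma$ along it. Adding these loops as generators keeps the same bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Geodesic}]
Only finitely many closed geodesics have length below a given bound. So, by Theorem \ref{Thm:Main}(2), it suffices to show that $\Vol(K)=O(\ell^{9/5})$ as $\ell=\ell(K)\to\infty$. Constants may depend on $N$.

Fix a geodesic triangulation of $N$. After a small isotopy, $K$ misses the $1$-skeleton, is transverse to the faces, and consists of $O(\ell)$ geodesic segments, each in one tetrahedron. In the Klein model the tetrahedra and segments are Euclidean. Let $\lambda$ be a longitude drawn with $O(\ell)$ segments. By \S\ref{Sub:Cusps} and the triangle inequality, one of the slopes $\lambda\pm7\mu$ has length at least $7$ on the maximal cusp. By \cite[Theorem 1.1]{FKP}, filling along it gives a closed hyperbolic manifold $N'$ with
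\[
\Vol(N')\ge\bigl(1-(2\pi/7)^2\bigr)^{3/2}\,\Vol(K).
\]

By van Kampen's theorem, $\pi_1N'$ is generated by the groups $\pi_1(\sigma\setminus K)$ of the tetrahedra and one stable letter for each face outside a maximal tree of the dual graph. There are three kinds of additional relation. First, for each point of $K$ on a face, a thin triangular loop around that point is identified in the two adjacent tetrahedra. Second, a small loop around each edge is killed. Third, the filling curve is killed. These relations involve $O(\ell)$ occurrences of stable letters and of based loops in the tetrahedra, and these loops have $O(\ell)$ segments in all.

By Lemma \ref{Lem:Tangle}, $\pi_1N'$ has a presentation of length $\tilde O(\ell^{7/4})$. Cooper's theorem \cite{C} says that $\Vol(N')$ is at most $\pi$ times this length. Hence $\Vol(K)=O(\ell^{9/5})$.
\end{proof}

\subsection{Angles between boundary slopes}

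\begin{proof}[Proof of Theorem \ref{Thm:Angle}]
Regard the manifold as a knot complement in any of its Dehn fillings, and scale the cusp torus to area $1$. Let $\alpha\in(0,\pi/2]$ be the largest angle between two boundary slopes. Volumes have a universal positive lower bound, so we may assume $\alpha<\pi/4$. Then all boundary slopes have representatives in one sector of angle $\alpha$.

Let $e$ be the unit vector bisecting the sector, and let $e'$ be a unit vector orthogonal to $e$. The two classes
\[
\xi,\ \eta=\frac{\cos(\alpha/2)\,e\pm\sin(\alpha/2)\,e'}{\sqrt{\sin\alpha}}
\]
satisfy the assumptions of Proposition \ref{Prop:Lengths}. Take the structure of Theorem \ref{Thm:HK} with $\mathcal{L}(8e')=2\pi i$. It has $x_{e'}=0$, and its visual area is $\pi|x_e|/4$. So $|x_e|\ge4c_0/\pi$. Proposition \ref{Prop:Lengths} now gives
\[
\frac{8c_0^2}{\pi^2}\cot\frac{\alpha}{2}
\ \le\ \frac{x_e^2}{2}\cot\frac{\alpha}{2}
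\ =\ x_\xi x_\eta
\ \le\ \Bigl(\frac{36}{\pi}\,(0.198)^2\,V\Bigr)^{1/3}.
\]
Since $\alpha\ge\tan(\alpha/2)$, the theorem follows.
\end{proof}

\begin{thebibliography}{CCGLS}

\bibitem[A]{A} I. Agol, \textit{Bounds on exceptional Dehn filling}, Geom. Topol. 4 (2000), 431--449.

\bibitem[AST]{AST} I. Agol, P. Storm and W. Thurston, \textit{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. 20 (2007), 1053--1077.

\bibitem[An]{An} M. Anderson, \textit{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006), 219--261.

\bibitem[AS]{AS} B. Aronov and M. Sharir, \textit{Almost tight bounds for eliminating depth cycles in three dimensions}, Discrete Comput. Geom. 59 (2018), 725--741.

\bibitem[BCW]{BCW} D. Bachman, D. Cooper and M. White, \textit{Large embedded balls and Heegaard genus in negative curvature}, Algebr. Geom. Topol. 4 (2004), 31--47.

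\bibitem[BP]{BP} M. Boileau and J. Porti, \textit{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272 (2001).

\bibitem[CF]{CF} B. Chazelle and J. Friedman, \textit{A deterministic view of random sampling and its use in geometry}, Combinatorica 10 (1990), 229--249.

\bibitem[C]{C} D. Cooper, \textit{The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group}, Proc. Amer. Math. Soc. 127 (1999), 941--942.

\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. Long and P. Shalen, \textit{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994), 47--84.

\bibitem[CS83]{CS83} M. Culler and P. Shalen, \textit{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983), 109--146.

\bibitem[CS84]{CS84} M. Culler and P. Shalen, \textit{Bounded, separating, incompressible surfaces in knot manifolds}, Invent. Math. 75 (1984), 537--545.

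\bibitem[CS99]{CS99} M. Culler and P. Shalen, \textit{Boundary slopes of knots}, Comment. Math. Helv. 74 (1999), 530--547.

\bibitem[D]{D} N. Dunfield, \textit{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999), 623--657.

\bibitem[F]{F} S. Francaviglia, \textit{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004), no. 9, 425--459.

\bibitem[FKP]{FKP} D. Futer, E. Kalfagianni and J. Purcell, \textit{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. 78 (2008), 429--464.

\bibitem[GL]{GL} C. Gordon and J. Luecke, \textit{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

\bibitem[GM]{GM} A. Guilloux and J. March\'e, \textit{Volume function and Mahler measure of exact polynomials}, Compos. Math. 157 (2021), 809--834.

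\bibitem[H]{H} A. Hatcher, \textit{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982), 373--377.

\bibitem[HT]{HT} A. Hatcher and W. Thurston, \textit{Incompressible surfaces in 2-bridge knot complements}, Invent. Math. 79 (1985), 225--246.

\bibitem[Ho]{Ho} C. Hodgson, \textit{Degeneration and regeneration of geometric structures on three-manifolds}, Ph.D. thesis, Princeton University, 1986.

\bibitem[HK]{HK} C. Hodgson and S. Kerckhoff, \textit{The shape of hyperbolic Dehn surgery space}, Geom. Topol. 12 (2008), 1033--1090.

\bibitem[IM1]{IM1} K. Ichihara and S. Mizushima, \textit{Crossing number and diameter of boundary slope set of Montesinos knot}, arXiv:math/0510370.

\bibitem[IM2]{IM2} K. Ichihara and S. Mizushima, \textit{Lower bounds on boundary slope diameters for Montesinos knots}, Kyungpook Math. J. 49 (2009), 321--348.

\bibitem[IMNS]{IMNS} M. Ishikawa, T. Mattman, K. Namiki and K. Shimokawa, \textit{Alternating knots with large boundary slope diameter}, arXiv:1911.08562.

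\bibitem[IMS]{IMS} M. Ishikawa, T. Mattman and K. Shimokawa, \textit{Exceptional surgery and boundary slopes}, Osaka J. Math. 43 (2006), 807--821.

\bibitem[KS]{KS} B. Klaff and P. Shalen, \textit{The diameter of the set of boundary slopes of a knot}, Algebr. Geom. Topol. 6 (2006), 1095--1112.

\bibitem[K]{K} S. Kojima, \textit{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. 49 (1998), 469--516.

\bibitem[L]{L} M. Lackenby, \textit{Word hyperbolic Dehn surgery}, Invent. Math. 140 (2000), 243--282.

\bibitem[LP]{LP} M. Lackenby and J. Purcell, \textit{Cusp volumes of alternating knots}, Geom. Topol. 20 (2016), 2053--2078.

\bibitem[MMR]{MMR} T. Mattman, G. Maybrun and K. Robinson, \textit{2-bridge knot boundary slopes: diameter and genus}, Osaka J. Math. 45 (2008), 471--489.

\bibitem[T]{T} W. Thurston, \textit{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

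\end{thebibliography}

\end{document}
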